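\documentclass[oneside,11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title{Uniqueness and Rigidity of Generalized Cylinders in Ricci Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if one blowup of a closed Ricci flow at a finite-time singularity is a generalized cylinder $(N\times\R^k)/\Gamma$, where $N$ is any closed Einstein manifold of positive scalar curvature, then the rescaled flow converges to this cylinder in a fixed gauge. We make no stability, integrability or obstruction hypothesis on $N$, and no curvature assumption on the flow. We also show that every complete shrinking soliton near such a cylinder is a quotient of a product $N'\times\R^k$, so that the cylinder is rigid whenever $N$ is. Both results extend to a class of non-Einstein cross-sections. The proof makes the convergence of entropy at the singular time quantitative, by means of an identity for eigenfunctions of the drift Laplacian.
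\end{abstract}

\maketitle

\section{Introduction}

We study solutions $(M^n,(g_t)_{t\in[-T,0)})$ of the Ricci flow
\[
\partial_t g_t=-2Rc(g_t)
\]
on a closed connected manifold, near a singular time $t=0$. Let $(4\pi|t|)^{-\frac n2}e^{-f_t}$ be a conjugate heat kernel based at the singular time (see Section 2). Along any sequence $t_i\nearrow0$, the rescalings $(M,|t_i|^{-1}g_{t_i},f_{t_i})$ subconverge to a possibly singular shrinking gradient Ricci soliton (GRS):
\[
Rc+\nabla^2f=\tfrac12g .
\]
This was proved in \cite{Nab,EMT,MM} for Type-I flows, in \cite{Bam18} under a Type-I bound on the scalar curvature, and in \cite{Bam20b} in general. Mantegazza and M\"uller \cite{MM} showed in the first setting, and Hallgren \cite{Hal} in the second, that the entropy of the kernel converges to the entropy of the soliton. The entropy of the limit is therefore independent of the sequence.

Much less is known about the limit itself. It is unique if it is closed and smooth \cite{SW,Ach,CMZ}. The basic noncompact models are the products $N\times\R^k$ with $N$ closed and Einstein, and their quotients. Li and Wang \cite{LW24} proved that $\mathbb S^{n-1}\times\R$ is isolated among shrinking GRS, and Colding and Minicozzi \cite{CM21} proved this for all round cylinders. Li and Zhang \cite{LZ} treated Einstein cross-sections which satisfy a stability condition and have an obstruction of order three. In these cases, uniqueness up to isometry follows because the model is isolated. Fang and Li \cite{FL} proved a \L ojasiewicz inequality, and convergence in a fixed gauge, at round cylinders and their quotients; see also the recent work of Bamler and Lai \cite{BL} on cylindrical flows.

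All results of this kind known to us restrict both the spectrum and the deformations of $N$. For example, they leave open the case of a K\"ahler-Einstein cubic surface $N$, which lies in a continuous family of Einstein metrics of equal entropy. The purpose of this paper is to settle the uniqueness and rigidity problems for every Einstein cross-section.

\begin{defn}\label{cyl}
Let $(N^m,g_N,f_N)$, $m\geq2$, be a closed connected shrinking GRS, and let $F_N$ be $f_N$ minus its average with respect to $e^{-f_N}dg_N$. We assume that
\begin{equation}\label{adm}
F_N\geq-1 .
\end{equation}
A \emph{generalized cylinder} is a quotient $(\bar M,\bar g)=(N\times\R^k)/\Gamma$, $k\geq1$, by a finite group of isometries which acts freely and preserves $f_N+\frac14|z|^2$. Its potential $\bar f$ is this function plus the constant for which $\int_{\bar M}(4\pi)^{-\frac n2}e^{-\bar f}d\bar g=1$, where $n=m+k$. We denote its entropy by $\Theta$.
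\end{defn}

If $N$ is Einstein, then $F_N=0$. Condition \eqref{adm} also holds for the Koiso-Cao soliton, where $F_N$ is about $0.53$ times a moment map with image $[-1,1]$. We do not know whether it can be dropped for non-Einstein $N$.

To state the first theorem, set $s=-\log|t|$. The \emph{modified flow} $(g(s),f(s))$ is the pullback of $(|t|^{-1}g_t,f_t)$ by the diffeomorphisms $\varphi_s$ generated by $-\nabla f_t$, the gradient being taken in $|t|^{-1}g_t$.

\begin{thm}\label{unique}
Suppose that $(M,|t_i|^{-1}g_{t_i},f_{t_i})$ converges in the pointed Cheeger-Gromov sense to a generalized cylinder $(\bar M,\bar g,\bar f)$, for some $t_i\nearrow0$ and some choice of basepoints. Then there is an open embedding $\Phi:\bar M\to M$ such that
\[
\Phi^*(g(s),f(s))\to(\bar g,\bar f)\qquad\text{in }C^\infty_{loc}(\bar M)\text{ as }s\to\infty .
\]
Moreover, $0\leq\Theta-\W(g(s),f(s))\leq Cs^{-1-\theta}$ for large $s$, where $\theta=\theta(N)>0$.
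\end{thm}

In particular, every sequence of times gives the same blowup. The hypothesis holds whenever one tangent flow in the sense of \cite{Bam20b} is the flow of $\bar M$. The second theorem describes all solitons near $\bar M$.

\begin{thm}\label{split}
Suppose that complete connected shrinking GRS $(M_i,g_i,f_i)$ converge in the pointed Cheeger-Gromov sense to a generalized cylinder $(\bar M,\bar g,\bar f)$. Then, for large $i$, $(M_i,g_i)$ is isometric to a quotient $(N_i\times\R^k)/\Gamma$, where the $N_i$ are closed shrinking GRS converging smoothly to $N$.
\end{thm}

Call a shrinking GRS \emph{rigid} if the members of any sequence of complete shrinking GRS converging to it are eventually isometric to it.

\begin{cor}\label{rigid}
In Theorem \ref{split}, $M_i$ has entropy $\Theta$ for large $i$. If $N$ is rigid, then so is $\bar M$.
\end{cor}

Our starting point is the proof of entropy convergence in \cite[Section 5]{Hal}. There the entropy is written in two ways, once with a nonpositive integrand and once with an integrand bounded below. As a result, the region where the geometry is unknown enters only through its heat kernel measure. We apply this at a radius determined by the error in the soliton equation, which reduces a \L ojasiewicz inequality to a splitting estimate inside that radius.

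The splitting estimate is the main new ingredient, and is easiest to see on an exact soliton. Let $L=\Delta-\nabla_{\nabla f}$, let $\nu$ be the weighted probability measure, and set $F=f-\int f\,d\nu$, so that $LF=-F$. If $Lu=-\lambda u$, then integrating the formulas for $Lu^2$ and $L|\nabla u|^2$ against $1$ and against $F$ gives
\begin{equation}\label{exact}
\int|\nabla^2u|^2d\nu=\lambda(\lambda-\tfrac12)\int u^2d\nu,\qquad
\int|\nabla^2u|^2F\,d\nu=(\lambda-1)(\lambda-\tfrac12)\int u^2F\,d\nu .
\end{equation}
Near $N\times\R^k$, we can take $u$ close to a Euclidean coordinate, so that $\lambda\approx\frac12$ and $\int u^2F\,d\nu\approx\int u^2d\nu$. Unless $\nabla^2u=0$, the average of $F$ with respect to $|\nabla^2u|^2d\nu$ is then close to $-1$. Separation of variables and \eqref{adm} rule this out.

The use of eigenfunctions with $\lambda\approx\frac12$ to propagate almost splitting is due to Colding and Minicozzi \cite{CM21}. The scheme of alternately improving and extending a cylindrical region comes from \cite{CIM,CM15}, and was carried out for Ricci flow in \cite{CM21,FL}. The role of \eqref{exact} resembles that of the Pohozaev identity of Giga and Kohn \cite{GK} for the semilinear heat equation. It replaces the computation of the obstruction on the kernel of the linearized operator, which is where hypotheses on $N$ were previously needed.

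Section 2 contains notation and the results we quote. In Section 3, we state the main estimate for almost solitons and control their potentials. Section 4 proves the splitting estimate, and Section 5 the entropy inequality. Theorem \ref{unique} is proved in Section 6, and Theorem \ref{split} and Corollary \ref{rigid} in Section 7.

\section{Preliminaries and Notation}

For a metric $g$ and a function $f$ on an $n$-manifold, we set
\[
d\nu:=(4\pi)^{-\frac n2}e^{-f}dg,\qquad L:=\Delta-\nabla_{\nabla f},\qquad S:=Rc+\nabla^2f-\tfrac12g,
\]
\[
w:=2\Delta f-|\nabla f|^2+R+f-n,\qquad \W(g,f):=\int(R+|\nabla f|^2+f-n)\,d\nu .
\]
We write $\|S\|$ for the norm in $L^2(\nu)$, and call $(g,f)$ \emph{normalized} if $\nu$ has mass one. The contracted Bianchi identity and the definitions give
\begin{equation}\label{ids}
\nabla w=2\operatorname{div}S-2S(\nabla f),\qquad R+|\nabla f|^2-f=2\tr S-w,\qquad Lf+f-\tfrac n2=w-\tr S .
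\end{equation}
If $g$ varies by $v$, and $\nu$ varies by a signed measure $\dot\nu$ of mass zero, then by \cite{Per} the first variation of $\W$ is
\begin{equation}\label{var}
-\int\langle S,v\rangle\,d\nu+\int w\,d\dot\nu .
\end{equation}

On the closed soliton $N$, we have $LF_N=-F_N$. By Bochner's formula, the first nonzero eigenvalue of $-L$ on $N$ is strictly larger than $\frac12$. Thus the spectrum of $-L$ on $N\times\R^k$ begins with the simple eigenvalue $0$, followed by $\frac12$, whose eigenspace is spanned by $z_1,\dots,z_k$. We let $\hat\nu$ be the weighted probability measure on $N\times\R^k$. The entropy of $N$ is $\Theta_N=\Theta+\log|\Gamma|$.

On a ball $B=B(x,r)$ of bounded geometry with $r\leq1$, any tensor $A$ satisfies the interpolation inequality
\begin{equation}\label{interp}
|\nabla^jA|(x)\leq Cr^{-C}\|A\|_{L^2(B)}^{q}\|A\|_{C^l(B)}^{1-q},\qquad q=\frac{l-j}{l+n/2},
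\end{equation}
where $j<l$ and $C$ depends on $l$. Note that $q\to1$ as $l\to\infty$.

As in \cite{MM,Hal}, a \emph{conjugate heat kernel based at the singular time} is any $C^\infty_{loc}$ limit of conjugate heat kernels based at points $(q_i,t_i')$ with $t_i'\nearrow0$. The corresponding modified flow is normalized, and satisfies
\begin{equation}\label{mod}
\partial_sg=-2S,\qquad\partial_sf=-\tr S,\qquad\partial_s\nu=0,\qquad\frac{d}{ds}\W=2\|S\|^2 .
\end{equation}

\begin{prop}\label{kernel}
For large $s$, the modified flow satisfies:\\
$(i)$ $w\leq0$,\\
$(ii)$ $R\geq-C$ and $f\geq-C$, with $C$ independent of $s$,\\
$(iii)$ $\int\psi^2d\nu-(\int\psi\,d\nu)^2\leq2\int|\nabla\psi|^2d\nu$ for all Lipschitz functions $\psi$.
\end{prop}

Here $(i)$ is Perelman's Harnack inequality \cite[Corollary 9.3]{Per}, $(ii)$ follows from the maximum principle and the heat kernel bound \cite[Theorem 7.1]{Bam20a}, and $(iii)$ is the Poincar\'e inequality of \cite{HN}. Each passes to limits of kernels. The next lemma is the argument of \cite[Section 5]{Hal} in the case of a smooth limit.

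\begin{lem}\label{entconv}
Under the hypothesis of Theorem \ref{unique}, $\W(g(s),f(s))\nearrow\Theta$ as $s\to\infty$.
\end{lem}

\begin{proof}
Let $D\subset\bar M$ be a compact domain, and let $D_i\subset M$ correspond to it under the convergence. At the given times, Proposition \ref{kernel} implies
\[
\int_{D_i}(R+|\nabla f|^2+f-n)\,d\nu-C(1-\nu(D_i))\leq\W=\int_Mw\,d\nu\leq\int_{D_i}w\,d\nu .
\]
Let $i\to\infty$, and then let $D$ exhaust $\bar M$. Both sides tend to $\Theta$, since $w\equiv\Theta$ on $\bar M$. Monotonicity gives the claim.
\end{proof}

We will use the \L ojasiewicz inequality on the cross-section.

\begin{thm}[Lemmas 2.2 and 3.1 in \cite{SW}]\label{SWthm}
For metrics $\gamma$ near $g_N$ in $C^\infty$, the functional $\W(\gamma,\cdot)$ has a unique normalized minimizer $\phi_\gamma$. It depends continuously on $\gamma$, and equals the normalized potential when $\gamma=g_N$. Moreover, there is $\theta_0\in(0,1]$ such that
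\[
|\W(\gamma,\phi_\gamma)-\Theta_N|\leq C\|S(\gamma,\phi_\gamma)\|^{1+\theta_0}.
\]
\end{thm}

\begin{lem}\label{pair}
If $(\gamma,\phi)$ is a normalized pair on $N$ which is sufficiently close in $C^\infty$ to the normalized soliton, then
\[
|\W(\gamma,\phi)-\Theta_N|\leq C\sigma^{1+\theta_0},\qquad\text{where }\sigma:=\sup|S|+\operatorname{osc}w .
\]
\end{lem}

\begin{proof}
Set $y:=\phi-\phi_\gamma$ and $\mu:=\W(\gamma,\phi_\gamma)$. Since $w(\gamma,\phi_\gamma)\equiv\mu$, we have
\[
w(\gamma,\phi)-\mu=2\Delta y-\langle\nabla(\phi+\phi_\gamma),\nabla y\rangle+y .
\]
The operator on the right fixes constants. It is close to $2L+1$ on the soliton, hence is uniformly invertible from $H^2$ to $L^2$. Thus $y$ is within $C\sigma$ of a constant in $H^2$. As both pairs are normalized, $\int e^yd\nu=1$, where $\nu$ is the measure of $(\gamma,\phi)$. This gives $\|y\|_{H^2}\leq C\sigma$, and then $|\int y\,d\nu|\leq C\sigma^2$. Therefore $\|S(\gamma,\phi_\gamma)\|\leq C\sigma$ and
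\[
\W(\gamma,\phi)-\mu=\int(|\nabla y|^2+y)\,d\nu=O(\sigma^2),
\]
so Theorem \ref{SWthm} applies.
\end{proof}

Finally, we need the following form of pseudolocality.

\begin{thm}\label{pseudo}
There is $c=c(n)>0$ with the following property. Let $g_t$ be a closed Ricci flow, or the flow induced by a complete shrinking GRS. If $|Rm|\leq r^{-2}$ and $\operatorname{inj}\geq r$ on $B_{g_{t_0}}(x,r)$ at time $t_0$, then $|Rm|\leq(cr)^{-2}$ on $B_{g_{t_0}}(x,cr)$ at all times in $[t_0,t_0+(cr)^2]$ at which the flow exists.
\end{thm}

For closed flows, see \cite[Theorem 10.3]{Per} and \cite{Lu}. For solitons, one combines the pseudolocality theorem of \cite{LW20} with \cite[Theorem 3.1]{Che}.

\section{Estimates for the Potential Function}

Throughout Sections 3--5, $(M_i,g_i,f_i,p_i)$ is a sequence of complete pointed weighted manifolds converging in the Cheeger-Gromov sense to $(\bar M,\bar g,\bar f,\bar p)$. We are also given positive numbers $\delta_i\to0$, and we set $\ell_i:=\log(1/\delta_i)$. We usually omit the index $i$, and constants are independent of it. Consider the following conditions:
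\begin{enumerate}
\item[(A)] $\|S\|\leq\delta$.
\item[(B)] On $B(p,10\sqrt\ell)$ we have $\operatorname{inj}\geq C^{-1}$, $|\nabla f|\leq C(1+|f|)$, and $|\nabla^jRm|+|\nabla^je^{-f}|\leq C_j$ for all $j\geq0$.
\item[(C)] $M$ is closed, $(g,f)$ is normalized, and $(ii)$, $(iii)$ of Proposition \ref{kernel} hold.
\end{enumerate}
We say that balls $B(p_i,\rho_i)$ are \emph{locally cylindrical} if, along any subsequence and for any $x_i\in B(p_i,\rho_i)$, the manifolds $(M_i,g_i,x_i)$ subconverge smoothly to a Riemannian quotient of $N\times\R^k$.

\begin{thm}\label{static}
Assume \textup{(A)} and \textup{(B)}.\\
$(i)$ The balls $B(p,\sqrt\ell)$ are locally cylindrical.\\
$(ii)$ If \textup{(C)} also holds, then $\W(g,f)\geq\Theta-\delta^{1+\theta}$ for large $i$, where $\theta:=\frac12\min\{\theta_0,\frac15\}$.
\end{thm}

We assume (A) and (B) until the end of Section 5, and we may pass to subsequences freely. We write $A\preceq B$, or $A=O^*(B)$, if for every $\eta>0$ we have $|A|\leq\delta^{-\eta}B$ for all large $i$, uniformly on the set under consideration. Thus $\ell^C\preceq1$ and $e^{C\sqrt\ell}\preceq1$. In particular, volume comparison gives $\operatorname{Vol}B(p,10\sqrt\ell)\preceq1$.

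We will use \eqref{interp} in the following form. Suppose that a tensor $A$ and each of its derivatives are $\preceq1$ on $B(x,\ell^{-1})$, and that its unweighted $L^2$ norm there is $\preceq\omega$, where $\omega\geq\delta^{10}$. Then $\nabla^jA(x)\preceq\omega$ for each $j\geq0$.

Let $\Omega_b$ be the component of $\{f\leq b\}$ containing $p$. Set
\[
\Omega:=\Omega_{3\ell/2},\qquad F:=f-\tfrac n2-w(p).
\]
Then $F$ converges to $\bar F=F_N+\frac14|z|^2-\frac k2$, since its limit differs from $\bar f$ by a constant and satisfies $L\bar F=-\bar F$.

\begin{lem}\label{potential}
There is a constant $b_0$ such that the following hold for large $i$.\\
$(i)$ $\Omega$ is a compact subset of $B(p,5\sqrt\ell)$, and is obtained from $\Omega_{b_0}\cong\{\bar f\leq b_0\}$ by attaching a collar of gradient lines of $f$, each of length at most $4\sqrt\ell$.\\
$(ii)$ On $\Omega$, we have $\big||\nabla f|^2-f\big|\leq C$, and $|\nabla^jf|\leq C_j$ for $j\geq2$.\\
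$(iii)$ On $\Omega$, the quantities $\nabla^jS$, $w-w(p)$ and $LF+F$ are $\preceq\delta e^{f/2}$.
\end{lem}

\begin{proof}
Let $x\in B(p,9\sqrt\ell)$ satisfy $f(x)\leq\frac32\ell$. By (B), $f$ has bounded oscillation on $B(x,\ell^{-1})$. The tensor
\[
e^{-2f}S=e^{-2f}(Rc-\tfrac12g)-e^{-f}\nabla^2e^{-f}+\nabla e^{-f}\otimes\nabla e^{-f}
\]
has bounded derivatives of all orders, and its $L^2$ norm on this ball is at most $C\delta e^{-3f(x)/2}$. By interpolation, $\nabla^j(e^{-2f}S)\preceq\delta e^{-3f/2}$ at $x$. Using $\nabla^2f=S-Rc+\frac12g$ and induction on $j$, we obtain
\[
\nabla^jS\preceq\delta e^{f/2}\leq\delta^{1/4},\qquad|\nabla^{j+2}f|\leq C_j
\]
at $x$. By \eqref{ids}, the gradients of $w$ and of $R+|\nabla f|^2-f$ are also $\preceq\delta e^{f/2}$ at $x$.

For any large $b_0$, the domains $\Omega_{b_0}$ converge smoothly to $\{\bar f\leq b_0\}$. Follow a gradient line of $f$ outward from $\partial\Omega_{b_0}$. As long as $f\leq\frac32\ell$ and the length is at most $4\sqrt\ell$, we have $R+|\nabla f|^2-f=-\Theta+o(1)$. Hence $\big||\nabla f|^2-f\big|\leq C$, with $C$ independent of $b_0$. If $b_0\geq2C$, then $|\nabla f|^2\geq\frac12f$, so the line reaches the level $\frac32\ell$ within length $2\sqrt{3\ell}<4\sqrt\ell$. This proves $(i)$ and $(ii)$. Integrating $\nabla w$ within $\Omega_{b_0}$ and along these lines bounds $w-w(p)$. Finally, $LF+F=w-w(p)-\tr S$ by \eqref{ids}.
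\end{proof}

By $(i)$, the covering $N\times\R^k\to\bar M$ determines a connected $\Gamma$-cover $\hat\Omega\to\Omega$. We lift all data to $\hat\Omega$, \emph{dividing the lifted measure $\nu$ by $|\Gamma|$}, and we write $\hat\Omega_b$ for the lift of $\Omega_b$. Fix a lift $\hat p$ of $p$. Then $(\hat\Omega,g,\nu,\hat p)$ converges to $N\times\R^k$ with the measure $\hat\nu$. Each $x\in\hat\Omega$ is joined to $\hat p$ by a path of length at most $5\sqrt\ell$ along which $f\leq\max\{f(x),b_0\}$.

\begin{lem}\label{hardy}
If a tensor $A$ on $\hat\Omega$ vanishes on the boundary, then
\begin{equation}\label{hardy1}
\int f|A|^2d\nu\leq4\int|\nabla A|^2d\nu+C\int|A|^2d\nu .
\end{equation}
If $A$ is a tensor and $\zeta$ is a function such that $\zeta A$ vanishes on the boundary, then
\begin{equation}\label{hardy2}
\int f\zeta^2|A|^2d\nu\leq\int\left(4|\nabla\zeta|^2|A|^2-4\zeta^2\langle LA,A\rangle+C\zeta^2|A|^2\right)d\nu .
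\end{equation}
\end{lem}

\begin{proof}
Lemma \ref{potential} gives $f\leq-Lf+C$ and $|\nabla f|^2\leq f+C$. Thus
\[
\int(f-C)|A|^2d\nu\leq2\int|\nabla f||A||\nabla A|\,d\nu\leq\frac12\int(f+C)|A|^2d\nu+2\int|\nabla A|^2d\nu,
\]
which is \eqref{hardy1}. For \eqref{hardy2}, use $\int|\nabla(\zeta A)|^2d\nu=\int(|\nabla\zeta|^2|A|^2-\zeta^2\langle LA,A\rangle)\,d\nu$.
\end{proof}

\section{Integration by Parts and Almost Splitting}

We begin with the only place where \eqref{adm} is used. We write $Rm(h)$ for the action of the curvature on symmetric two-tensors, with $Rm(g)=Rc$.

\begin{lem}\label{model}
Let $h\in L^2(\hat\nu)$ be a nonzero symmetric two-tensor on $N\times\R^k$ satisfying $Lh+2Rm(h)=\frac12h$. Then
\[
\int|h|^2\bar F\,d\hat\nu>-\int|h|^2d\hat\nu .
\]
\end{lem}

\begin{proof}
The bundle of symmetric two-tensors is pulled back from a bundle on $N$. On it, $L+2Rm$ is the sum of a self-adjoint elliptic operator on $N$ and the drift Laplacian $L_z$ of $\R^k$. Expand $h=\sum_\alpha\phi_\alpha(z)e_\alpha$ in an orthonormal eigenbasis of the first operator. Each nonzero $\phi_\alpha$ is an $L^2$ eigenfunction of $L_z$. It is therefore a polynomial, of some degree $j$, which is orthogonal to all polynomials of lower degree. Integrating by parts gives
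\[
\int_{\R^k}\phi_\alpha^2\left(\frac{|z|^2}4-\frac k2\right)e^{-\frac{|z|^2}4}dz=\int_{\R^k}\phi_\alpha\,(z\cdot\nabla\phi_\alpha)\,e^{-\frac{|z|^2}4}dz=j\int_{\R^k}\phi_\alpha^2e^{-\frac{|z|^2}4}dz\geq0 .
\]
Summing over $\alpha$, we get
\[
\int|h|^2\bar F\,d\hat\nu\geq\int|h|^2F_N\,d\hat\nu\geq-\int|h|^2d\hat\nu .
\]
Equality would force $F_N=-1$ on an open set, contradicting $LF_N=-F_N$.
\end{proof}

Let $\lambda_0<\lambda_1\leq\cdots$ be the Dirichlet eigenvalues of $-L$ on $\hat\Omega$, with eigenfunctions $u_a$ normalized by $\int u_au_b\,d\nu=2\delta_{ab}$.

\begin{lem}\label{eigen}
After passing to a subsequence and rotating $\R^k$, we have
\[
\lambda_a\to\tfrac12,\qquad u_a\to z_a\ \text{ in }C^\infty_{loc},\qquad\int u_a^2F\,d\nu\to2
\]
for $1\leq a\leq k$. Moreover, $\nabla^ju_a\preceq1$ on $\hat\Omega_{3\ell/2-1}$ for each $j\geq0$.
\end{lem}

\begin{proof}
Transplanting compactly supported test functions shows that each $\limsup\lambda_a$ is at most the corresponding eigenvalue of $N\times\R^k$. Apply \eqref{hardy2} with $A=u_a$ and $\zeta=e^{\beta f/2}$, where $0<\beta<1$. Since $4|\nabla\zeta|^2\leq\beta^2(f+C)\zeta^2$, we get $\int((1-\beta^2)f-C)e^{\beta f}u_a^2\,d\nu\leq0$. Hence
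\begin{equation}\label{agmon}
\int e^{\beta f}u_a^2\,d\nu\leq C(\beta).
\end{equation}
By local elliptic estimates and \eqref{agmon}, $u_0,\dots,u_k$ subconverge to orthogonal eigenfunctions on $N\times\R^k$, with no loss of $L^2$ norm. The description of the spectrum in Section 2 identifies the limits. By \eqref{agmon} again,
\[
\int u_a^2F\,d\nu\to\int z_a^2\bar F\,d\hat\nu=\tfrac14\int z_a^2(z_a^2-2)\,d\hat\nu=2 .
\]
Since $\beta<1$ is arbitrary and $f\leq\frac32\ell$, \eqref{agmon} also gives $\int u_a^2\,dg\preceq1$. Interior estimates on balls of radius $\ell^{-1}$ now give the last assertion.
\end{proof}

From now on, set $\omega:=\delta^{1/2}e^{f/3}$.

\begin{prop}\label{key}
For $1\leq a\leq k$, we have $\lambda_a-\frac12\preceq\delta$, and $\nabla^ju_a\preceq\omega$ on $\hat\Omega_{4\ell/3}$ for each $j\geq2$.
\end{prop}

\begin{proof}
Write $u=u_a$, $\lambda=\lambda_a$ and $h=\nabla^2u$. The product rule and Bochner's formula give
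\begin{align}
\tfrac12Lu^2&=|\nabla u|^2-\lambda u^2,\label{b1}\\
\tfrac12L|\nabla u|^2&=|h|^2-(\lambda-\tfrac12)|\nabla u|^2+S(\nabla u,\nabla u).\label{b2}
\end{align}
Commuting derivatives, we also have
\[
Lh+2Rm(h)=(1-\lambda)h+E,
\]
where
\[
E_{ij}=S_{il}h_{lj}+S_{jl}h_{li}+(\nabla_iS_{jl}+\nabla_jS_{il}-\nabla_lS_{ij})\nabla_lu .
\]
By Lemmas \ref{potential} and \ref{eigen}, $E$ and its derivatives are $\preceq\delta e^{f/2}$ on $\hat\Omega_{3\ell/2-1}$.

Let $\chi$ be a fixed cutoff function of $f-\frac32\ell$, equal to $1$ where $f\leq\frac32\ell-2$ and to $0$ where $f\geq\frac32\ell-1$. Set $\epsilon:=\int\chi^2|h|^2d\nu$.

\medskip
\noindent\textbf{Claim:} $\epsilon\preceq\delta$ and $\lambda-\frac12\preceq\delta$.

The support of $\nabla\chi$ has measure $\preceq\delta^{3/2}$, and $\int e^{f/2}d\nu\preceq1$. So Lemma \ref{potential}$(iii)$ implies that, for any smooth function $\psi$ with $\psi\preceq1$ on the support of $\chi$,
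\[
\int\chi^2L\psi\,d\nu=O^*(\delta),\qquad\int\chi^2F\,L\psi\,d\nu=-\int\chi^2F\psi\,d\nu+O^*(\delta).
\]
Integrate \eqref{b2} against $\chi^2$, and integrate \eqref{b1} and \eqref{b2} against $\chi^2F$. This gives
\begin{align}
\epsilon&=(\lambda-\tfrac12)\int\chi^2|\nabla u|^2d\nu+O^*(\delta),\label{i1}\\
\int\chi^2|\nabla u|^2F\,d\nu&=(\lambda-\tfrac12)\int\chi^2u^2F\,d\nu+O^*(\delta),\label{i2}\\
\int\chi^2|h|^2F\,d\nu&=(\lambda-1)\int\chi^2|\nabla u|^2F\,d\nu+O^*(\delta).\label{i3}
\end{align}
Here $\int\chi^2|\nabla u|^2d\nu\to1$, by local convergence and $\int|\nabla u|^2d\nu=2\lambda$. Also $\int\chi^2u^2F\,d\nu\to2$, by Lemma \ref{eigen} and \eqref{agmon}. In view of \eqref{i1}, it suffices to bound $\epsilon$.

Suppose instead that $\epsilon\geq\delta^{1-\eta}$ along a subsequence, for some $\eta>0$. Then the error terms are $o(\epsilon)$, and \eqref{i1}--\eqref{i3} yield
\begin{equation}\label{minusone}
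\frac1\epsilon\int\chi^2|h|^2F\,d\nu\to-1 .
\end{equation}
The tensors $\epsilon^{-1/2}h$ are locally bounded in $L^2$, and $\epsilon^{-1/2}E\to0$ in $C^\infty_{loc}$. They therefore subconverge smoothly to a solution $\bar h$ of $L\bar h+2Rm(\bar h)=\frac12\bar h$ on $N\times\R^k$. Since $F$ is bounded below, \eqref{minusone} shows that the probability measures $\epsilon^{-1}\chi^2|h|^2d\nu$ give mass at most $C/b$ to $\{f\geq b\}$. Thus $\int|\bar h|^2d\hat\nu=1$, while Fatou's lemma gives $\int|\bar h|^2\bar F\,d\hat\nu\leq-1$. This contradicts Lemma \ref{model}. $\square$

\medskip
Now apply \eqref{hardy2} with $A=h$ and $\zeta=\chi e^{f/6}$. We have
\[
|Lh|\leq C|h|+|E|,\qquad 4|\nabla\zeta|^2\leq\tfrac29(f+C)\zeta^2+8|\nabla\chi|^2e^{f/3}.
\]
Where $f$ is large, the multiples of $\zeta^2|h|^2$ on the right of \eqref{hardy2} can be absorbed into the left side. We obtain
\[
\int\chi^2e^{f/3}|h|^2d\nu\leq C\epsilon+C\int\left(\chi^2|E|^2+|\nabla\chi|^2|h|^2\right)e^{f/3}d\nu\preceq\delta+\delta^{3/2}+\delta .
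\]
Thus the unweighted $L^2$ norm of $h$ on $B(x,\ell^{-1})$ is $\preceq\omega(x)$ for $x\in\hat\Omega_{4\ell/3}$, and interpolation finishes the proof.
\end{proof}

\begin{prop}\label{chart}
There are pairs $(\gamma,\phi)$ on $N$ converging smoothly to $(g_N,\bar f|_{N\times\{0\}})$, and embeddings
\[
\Psi:N\times\{|z|\leq\sqrt{5\ell}+1\}\to\hat\Omega
\]
whose images contain $\hat\Omega_{6\ell/5}$, such that for each $j\geq0$,
\begin{equation}\label{close}
\left|\nabla^j(\Psi^*g-\gamma-dz^2)\right|+\left|\nabla^j(\Psi^*f-\phi-\tfrac14|z|^2)\right|\preceq\delta^{1/2}e^{|z|^2/12}\preceq\delta^{1/12}.
\end{equation}
\end{prop}

\begin{proof}
We work on $\hat\Omega_{4\ell/3}$, where $\omega\leq\delta^{1/18}$, and sum over repeated indices. Let $u=(u_1,\dots,u_k)$ and $G_{ab}=\langle\nabla u_a,\nabla u_b\rangle$. Since $G(\hat p)\to I$, we may replace $u$ by $G(\hat p)^{-1/2}u$, so that $G(\hat p)=I$. The derivative bounds of Proposition \ref{key} persist, and $Lu+\frac12u\preceq\delta$. Integrating $\nabla G$ along paths from $\hat p$ gives $G-I\preceq\omega$. The vector fields $X_a:=(G^{-1})_{ab}\nabla u_b$ therefore satisfy
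\begin{equation}\label{fields}
X_au_b=\delta_{ab},\qquad X_a-\nabla u_a\preceq\omega,\qquad\nabla^{j+1}X_a\preceq\omega,\qquad X_af-\tfrac12u_a\preceq\omega .
\end{equation}
The last estimate follows from $\langle\nabla f,\nabla u\rangle=\Delta u-Lu$.

Because $u\to z$ locally smoothly, one component of $u^{-1}(0)$ is a small graph over $N\times\{0\}$. Identify it with $N$, and let $(\gamma,\phi)$ be the restriction of $(g,f)$ to it. Let $\Psi(x,z)$ be the time-one flow of $z_aX_a$ starting at $x\in N$. Then $u\circ\Psi=z$. As long as the flow line stays in $\hat\Omega_{4\ell/3}$, \eqref{fields} gives
\[
f\circ\Psi=\phi+\tfrac14|z|^2+o(1).
\]
Since $\frac54<\frac43$, it follows that $\Psi$ is defined for $|z|\leq\sqrt{5\ell}+2$. It also follows that $\omega\leq C\delta^{1/2}e^{|z|^2/12}$ along the flow line. Integrating \eqref{fields} again proves the $C^0$ estimate for $\Psi^*f$.

For the metric, set $\Psi_t(x,z):=\Psi(x,tz)$. Then $\Psi_0^*g=\gamma$ and $\Psi_t^*du_a=t\,dz_a$. With $\odot$ denoting the symmetrized product,
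\[
\frac{\partial}{\partial t}\left(\Psi_t^*g-t^2dz^2\right)=z_a\Psi_t^*\mathcal L_{X_a}g+2\,dz_a\odot\Psi_t^*(X_a^\flat-du_a).
\]
As long as $\Psi_t^*g\leq2(\gamma+dz^2)$, the right side is $\preceq\delta^{1/2}e^{|z|^2/12}$. By continuity, this holds up to $t=1$, which proves the $C^0$ estimate for $\Psi^*g$.

The fields $X_a$ have bounded derivatives of all orders, and the flow lines have length $O(\sqrt\ell)$. By Gronwall's inequality, the derivatives of $\Psi$ of order $j$ are at most $C_je^{C_j\sqrt\ell}\preceq1$. Interpolation now gives \eqref{close}.

In particular, $\Psi$ is an immersion. It is injective because $u\circ\Psi=z$ and each flow map is injective. The connected set $\hat\Omega_{6\ell/5}$ meets the image of $\Psi$, but misses its boundary, where $f\geq\frac54\ell-C$. So it lies in the image.
\end{proof}

\noindent\emph{Proof of Theorem \ref{static}$(i)$.} Since $|\nabla f|^2\leq f+C$, we have $B(p,\sqrt\ell)\subset\Omega_\ell$ for large $i$. Let $\hat x_i\in\hat\Omega$ be lifts of points $x_i$ in these balls. By Proposition \ref{chart}, $(\hat\Omega,g,\hat x_i)$ subconverges to $N\times\R^k$. By (B), $(M_i,g_i,x_i)$ subconverges as well. The covering maps subconverge to a local isometry between the complete limits, which is a Riemannian covering. $\square$

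\section{Proof of the Entropy Inequality}

We now assume (C) as well. Proposition \ref{chart} places $(g,f)$ at distance about $\delta^{1/2}$ from a product. An arbitrary product at this distance is not accurate enough to prove Theorem \ref{static}$(ii)$, so we will average over $\R^k$ to remove the linear terms. First we discard the complement of the chart.

Let $\zeta(z)$ be a cutoff function with bounded derivatives, equal to $1$ for $|z|\leq\sqrt{5\ell}$ and to $0$ for $|z|\geq\sqrt{5\ell}+1$. On $N\times\R^k$, define
\[
g':=\zeta\Psi^*g+(1-\zeta)(\gamma+dz^2),\qquad f':=\zeta\Psi^*f+(1-\zeta)(\phi+\tfrac14|z|^2)+c,
\]
where the constant $c$ is chosen so that $(g',f')$ is normalized.

\begin{lem}\label{tail}
$\W(g,f)\geq\W(g',f')-\log|\Gamma|-O^*(\delta^{6/5})$.
\end{lem}

\begin{proof}
Let $\psi$ equal $\min\{1,\frac65\ell-f\}$ on $\Omega_{6\ell/5}$, and zero elsewhere on $M$. The Poincar\'e inequality gives
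\[
\nu(\{\psi=0\})\,\nu(\{\psi=1\})\leq2\int_M|\nabla\psi|^2d\nu\preceq\delta^{6/5}.
\]
Since $\nu(\{\psi=1\})\to1$, we get $\nu(M\setminus\Omega_{6\ell/5})\preceq\delta^{6/5}$. As in Lemma \ref{entconv}, the lower bound on the entropy integrand then implies
\[
\W(g,f)\geq\int_{\Omega_{6\ell/5}}(R+|\nabla f|^2+f-n)\,d\nu-O^*(\delta^{6/5}).
\]
On $\Psi^{-1}(\hat\Omega_{6\ell/5})$, the pair $(g',f'-c)$ is a $|\Gamma|$-fold cover of $(\Omega_{6\ell/5},g,f)$. On the complement we have $\frac14|z|^2\geq\frac65\ell-C$, so its contributions to the mass and to the entropy of $(g',f'-c)$ are $\preceq\delta^{6/5}$. Hence $c=\log|\Gamma|+O^*(\delta^{6/5})$, and the claim follows.
\end{proof}

\begin{prop}\label{average}
$\W(g',f')-\Theta_N\preceq\delta^{5/4}+\delta^{1+\theta_0}$.
\end{prop}

\begin{proof}
We describe a normalized pair on $N\times\R^k$ by $Q=(g,\rho)$, where $\rho=d\nu/d\hat\nu$. These pairs form a convex set. By \eqref{var},
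\[
D\W_Q(v,\psi)=\int\left(-\rho\langle S,v\rangle_g+w\psi\right)d\hat\nu=:\int\langle\mathcal E(Q),(v,\psi)\rangle\,d\hat\nu
\qquad\text{when }\int\psi\,d\hat\nu=0 .
\]
All pairs below are uniformly $C^2$-close to $(g_N+dz^2,1)$, and have bounded derivatives of each order. The Gaussian weight therefore justifies integration by parts and differentiation under the integral. The expression $\mathcal E(Q)$ is a smooth function of the $2$-jet of $Q$. Since the model potential grows quadratically, this function and its derivatives in the jet variables are bounded by $C(1+|z|^2)$.

Let $P=(g',\rho')$ correspond to $(g',f')$. Lemma \ref{potential}$(iii)$ gives
\begin{equation}\label{gradP}
\mathcal E(P)-(0,w(p)+c)\preceq\delta e^{|z|^2/8}\qquad\text{where }|z|^2\leq5\ell .
\end{equation}
The integral of $(1+|z|^2)e^{-|z|^2/4}$ over $\{|z|^2\geq5\ell\}$ is $\preceq\delta^{5/4}$.

Call $Q$ a \emph{product} if $Q=(\gamma_1+dz^2,\rho_1)$, with $\gamma_1$ and $\rho_1$ defined on $N$. In this case $S$, $w$ and $\W$ coincide with those of the corresponding pair on $N$. Let $P_1$ be the product for which $(\gamma_1,\rho_1)$ is the Gaussian average over $z$ of $(g'|_{TN\otimes TN},\rho')$, and set $\kappa:=P-P_1$. For any product $Q$, $\mathcal E(Q)$ is independent of $z$, and its tensor part is tangent to $N$. Thus
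\begin{equation}\label{orth}
D\W_Q(\kappa)=0\qquad\text{for every product }Q .
\end{equation}
Write $[\kappa]:=|\kappa|+|\nabla\kappa|+|\nabla^2\kappa|$. By \eqref{close}, $P_1$ differs from the product $(\gamma+dz^2,\phi+\frac14|z|^2+c)$ by $O^*(\delta^{1/2})$ in every $C^j$ norm. So $[\kappa]\preceq\delta^{1/2}e^{|z|^2/12}$ on the support of $\zeta$, and $[\kappa]\preceq\delta^{1/2}$ elsewhere. Uniformly on $N$, we conclude that
\begin{equation}\label{moments}
\int_{\R^k}(1+|z|^2)[\kappa]^je^{-\frac{|z|^2}4}dz\preceq\delta^{j/2}\qquad\text{for }j=2,3 .
\end{equation}

\noindent\textbf{Claim 1:} $\W(P)-\W(P_1)\preceq\delta^{5/4}$.

Set $y(t):=\W(P_1+t\kappa)$. Then $y'(0)=0$ by \eqref{orth}, and $y'''\preceq\delta^{3/2}$ by \eqref{moments}. The constant in \eqref{gradP} pairs to zero with $\kappa$, and $\frac18+\frac1{12}<\frac14$. Hence $y'(1)\preceq\delta^{3/2}+\delta^{5/4}$. The claim follows from the trapezoid rule
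\[
\left|y(1)-y(0)-\tfrac12(y'(0)+y'(1))\right|\leq\tfrac1{12}\sup|y'''| .\qquad\square
\]

\noindent\textbf{Claim 2:} The product $P_1$ satisfies $\sup|S|+\operatorname{osc}w\preceq\delta$.

Let $\xi=(v,\psi)$ be a smooth variation defined on $N$ with $\int\psi\,d\hat\nu=0$, and set $e(t):=D\W_{P_1+t\kappa}(\xi)$. By \eqref{orth} and the symmetry of second derivatives,
\[
e'(0)=\frac{d}{dr}\Big|_{r=0}D\W_{P_1+r\xi}(\kappa)=0 .
\]
By \eqref{moments} and \eqref{gradP} respectively, $e''$ and $e(1)$ are $\preceq\delta\|\xi\|_{L^1(N)}$, uniformly in $\xi$. Hence the same bound holds for $e(0)=D\W_{P_1}(\xi)$, and the claim follows by duality. $\square$

\medskip
The cross-section of $P_1$ converges smoothly to the normalized soliton $N$. Claim 2 and Lemma \ref{pair} therefore give $\W(P_1)-\Theta_N\preceq\delta^{1+\theta_0}$. Together with Claim 1, this proves the proposition.
\end{proof}

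\noindent\emph{Proof of Theorem \ref{static}$(ii)$.} Combine Lemma \ref{tail} and Proposition \ref{average} with $\Theta=\Theta_N-\log|\Gamma|$. $\square$

\section{Uniqueness of the Blowup}

In this section, we assume the hypothesis of Theorem \ref{unique}. By Lemma \ref{entconv} and \eqref{mod},
\begin{equation}\label{finite}
\int_s^\infty\|S\|^2ds'\to0\qquad\text{as }s\to\infty .
\end{equation}
It remains to arrange condition (B). For each $s$, let $g^s_t:=e^s\varphi_s^*g_{e^{-s}t}$ be the rescaled Ricci flow with $g^s_{-1}=g(s)$.

\begin{defn}
A pair $(x,s)$ is \emph{regular} if the flow $g^s_t$ satisfies $|Rm|\leq2\max|Rm_N|+1$ on $B_{g(s)}(x,1)\times[-2,-\frac12]$. A set of pairs $(x,s)$ is \emph{controlled} if, for each $j\geq0$, the flows $g^s_t$ satisfy a common bound for $|\nabla^jRm|$ on $B_{g(s)}(x,\frac12)\times[-1,-\frac12]$.
\end{defn}

By Shi's estimates, the set of all regular pairs is controlled.

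\begin{lem}\label{local}
On a controlled set, the bounds in \textup{(B)} hold with uniform constants. Moreover, for any $j\geq0$, $b<\infty$ and $q\in(0,1)$, we have $|\nabla^jS|\leq C(j,b,q)\|S\|^q$ at those pairs of the set where $f\leq b$.
\end{lem}

\begin{proof}
Perelman's no-local-collapsing theorem bounds the injectivity radius. The rescaled kernel $K$ solves the conjugate heat equation, and has mass one. Local parabolic estimates therefore bound $K$ and all of its derivatives on $B_{g(s)}(x,\frac14)\times[-1,-\frac34]$. If $K\leq A$ there, then the local gradient estimate \cite[Theorem 10]{EKNT} gives
\[
|\nabla\log K|\leq C\left(1+\log\frac AK\right)
\]
at time $-1$, on a ball of definite radius around $x$. This proves the first assertion.

If $f(x)\leq b$, it follows that $f$ and all of its derivatives are bounded on that ball. The second assertion is then a consequence of \eqref{interp}.
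\end{proof}

\begin{lem}\label{extend}
Suppose that $s_i\to\infty$, that $(M,g(s_i),f(s_i),p_i)$ converges to $(\bar M,\bar g,\bar f,\bar p)$, and that the balls $B_{g(s_i)}(p_i,\rho_i)$ are locally cylindrical, where $\rho_i\to\infty$. Then, for large $i$, the pairs $(x,s)$ with
\[
s\in[s_i,s_i+20],\qquad x\in B_{g(s)}\left(p_i,\tfrac12e^{(s-s_i)/2}\rho_i\right)
\]
form a controlled set, and those with $s\geq s_i+1$ are regular.
\end{lem}

\begin{proof}
Write $g^i_t:=g^{s_i}_t$ and $B_i:=B_{g(s_i)}(p_i,\rho_i)$. Suppose that $x_i\in B_i$, and that $(M,g^i_{-1},x_i)$ converges to a quotient of $N\times\R^k$. Theorem \ref{pseudo} applies at all points at bounded distance from $x_i$, at a uniform scale. Along with Shi's estimates for smooth initial data, it shows that the flows subconverge smoothly on some interval $[-1,-1+c']$ to a complete flow of bounded curvature. By uniqueness \cite{CZ}, this is the quotient of the self-similar flow on $N\times\R^k$. We can repeat this step, and its length is bounded below on compact subintervals of $[-1,0)$. So the convergence holds on $[-1,0)$.

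Since the $x_i$ were arbitrary, each derivative of the curvature of $g^i_t$ is uniformly bounded for $t\in[-1,-e^{-21}]$, on any neighborhood of $B_i$ of fixed radius. On this set we also have $|Rm|\leq|t|^{-1}\max|Rm_N|+o(1)$. Perelman's distance estimate \cite[Lemma 8.3(b)]{Per} then gives $B_{g^i_t}(p_i,\rho_i-C)\subset B_i$ for these times.

For $t=-e^{s_i-s}$, the metric $g(s)$ is isometric to $|t|^{-1}g^i_t$. Under this isometry, $p_i$ corresponds to a point $p_i(t)$ which moves with velocity $-\nabla f$. As long as $p_i(t)\in B_i$ and $f(p_i,s)\leq\bar f(\bar p)+1$, Lemma \ref{local} bounds this velocity, and gives $|\partial_sf(p_i,s)|\leq C\|S\|^{1/2}$. By \eqref{finite}, both conditions persist for $s\leq s_i+20$, and $p_i(t)$ stays at bounded distance from $p_i$. Thus $B_{g^i_t}(p_i(t),\frac12\rho_i)\subset B_i$, and the lemma follows by rescaling.
\end{proof}

\noindent\emph{Proof of Theorem \ref{unique}.} Set $\hat s_i:=-\log|t_i|$. Let $\Phi_i$ be the embeddings of an exhaustion of $\bar M$ for which $\Phi_i^*(g(\hat s_i),f(\hat s_i))\to(\bar g,\bar f)$, and set $p_i:=\Phi_i(\bar p)$. Choose $\rho_i\to\infty$ so slowly that Lemma \ref{extend} applies at the times $\hat s_i$.

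For each $i$ and each $j\geq0$, define
\[
\sigma_j:=\hat s_i+1+10j,\qquad a_j:=\Theta-\W(g(\sigma_j),f(\sigma_j)),\qquad e_j:=\sqrt{a_j-a_{j+1}} .
\]
By \eqref{mod}, we can choose $s_j\in[\sigma_j,\sigma_j+1]$ with $\|S(s_j)\|\leq e_j$. Choose $\delta_0>e_0$ tending to zero as $i\to\infty$, so slowly that $20\sqrt{\log(1/\delta_0)}\leq\rho_i$. Then set
\[
\delta_{j+1}^2:=e_{j+1}^2+\tfrac12\delta_j^2,\qquad\ell_j:=\log(1/\delta_j),\qquad b_j:=a_{j+1}+\delta_j^2 .
\]
These numbers satisfy
\begin{equation}\label{bj}
\ell_{j+1}\leq\ell_j+1,\qquad b_j-b_{j+1}=\tfrac12\delta_j^2,\qquad\delta_j^2\leq b_j\leq b_0 .
\end{equation}
By Lemma \ref{entconv}, $b_0\to0$ as $i\to\infty$. Consider the following two statements:
\begin{enumerate}
\item[$(R_j)$] $(x,s)$ is regular whenever $s\in[\sigma_j,\sigma_{j+1}]$ and $x\in B_{g(s)}(p_i,10\sqrt{\ell_j})$.
\item[$(L_j)$] $a_{j+1}\leq\delta_j^{1+\theta}$.
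\end{enumerate}
Lemma \ref{extend} shows that $(R_0)$ holds for large $i$.

\medskip
\noindent\textbf{Claim 1:} Let $J=J_i\leq\infty$ be such that $(R_j)$ holds for $j\leq J$, and $(L_j)$ holds for $j<J$. Then $\Phi_i^*(g(s),f(s))\to(\bar g,\bar f)$ in $C^\infty_{loc}$ as $i\to\infty$, uniformly for $s\in[\hat s_i,\sigma_{J+1})$.

Set $q:=1-\frac\theta2$ and $\alpha:=1-\frac{2-q}{1+\theta}\in(0,1)$. For $j<J$ we have $b_j\leq2\delta_j^{1+\theta}$, so \eqref{bj} and concavity give
\[
b_j^\alpha-b_{j+1}^\alpha\geq\tfrac\alpha2b_j^{\alpha-1}\delta_j^2\geq C^{-1}\delta_j^q .
\]
Thus $\sum_{j\leq J}\delta_j^q\leq Cb_0^\alpha+b_0^{q/2}$. By H\"older's inequality and \eqref{finite},
\begin{equation}\label{length}
\int_{\hat s_i}^{\sigma_{J+1}}\|S\|^qds\to0\qquad\text{as }i\to\infty .
\end{equation}
Let $D\subset\bar M$ be a closed ball around $\bar p$. As long as $\frac12\bar g\leq\Phi_i^*g(s)\leq2\bar g$ and $|\Phi_i^*f(s)-\bar f|\leq1$ on $D$, the points of $\Phi_i(D)$ belong to a controlled set. This follows from Lemma \ref{extend} for $s\leq\sigma_0$, and from $(R_j)$ afterwards. Lemma \ref{local} then gives $|\nabla^lS|\leq C(l,D)\|S\|^q$ there. Integrating \eqref{mod} and using \eqref{length}, we see that the two bounds persist. Induction on the number of derivatives gives the claim. $\square$

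\medskip
\noindent\textbf{Claim 2:} For large $i$, $(R_j)$ and $(L_j)$ hold for all $j$.

Otherwise, along a subsequence, there is a first $J=J_i$ for which $(L_J)$ or $(R_{J+1})$ fails. By Claim 1, $(M,g(s_J),f(s_J),p_i)$ converges to $(\bar M,\bar g,\bar f,\bar p)$. With $\delta=\delta_J$, this sequence satisfies (A) by the choice of $s_J$, (B) by $(R_J)$ and Lemma \ref{local}, and (C) by Proposition \ref{kernel}. Theorem \ref{static}$(ii)$ gives
\[
a_{J+1}\leq\Theta-\W(g(s_J),f(s_J))\leq\delta_J^{1+\theta}
\]
for large $i$, which is $(L_J)$. By Theorem \ref{static}$(i)$, Lemma \ref{extend} applies at the times $s_J$, with radii $\sqrt{\ell_J}$. For $s\in[\sigma_{J+1},\sigma_{J+2}]$ we have $9\leq s-s_J\leq20$, and
\[
\tfrac12e^{9/2}\sqrt{\ell_J}\geq10\sqrt{\ell_J+1}\geq10\sqrt{\ell_{J+1}} .
\]
So $(R_{J+1})$ holds as well, a contradiction. $\square$

\medskip
We may therefore apply Claim 1 with $J=\infty$. Choose $r_i\to\infty$ slowly, and set $U_i:=\Phi_i(B(\bar p,r_i))$. By \eqref{length} and Lemma \ref{local}, $(g(s),f(s))$ converges smoothly on $U_i$ as $s\to\infty$, for each large $i$. The limit $(g_\infty,f_\infty)$ is defined on $U:=\bigcup_{i\geq i_0}U_i$, and Claim 1 gives
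\[
\Phi_i^*(g_\infty,f_\infty)\to(\bar g,\bar f)\qquad\text{in }C^\infty_{loc}(\bar M).
\]
For some fixed $r$, the sets $\Phi_i(B(\bar p,r))$ have $\nu$-measure greater than $\frac12$. Since $\nu$ is independent of $s$, they intersect pairwise. Thus, if $i_0$ is large, $U$ is connected and the points $p_i$ lie in a compact subset of $U_{i_0}$. As the $U_i$ contain compact $g_\infty$-balls around $p_i$ of arbitrarily large radius, $(U,g_\infty)$ is complete. By the Arzel\`a-Ascoli theorem, the $\Phi_i$ subconverge to an isometry $\Phi:(\bar M,\bar g)\to(U,g_\infty)$ with $\Phi^*f_\infty=\bar f$. This is the required embedding.

Finally, fix a large $i$. By \eqref{bj} and $(L_j)$, we have $b_j-b_{j+1}\geq C^{-1}b_j^{2/(1+\theta)}$. The increments of $b_j^{-(1-\theta)/(1+\theta)}$ are therefore bounded below, so $b_j\leq Cj^{-(1+\theta)/(1-\theta)}$. This implies the stated rate. $\square$

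\section{Rigidity of Generalized Cylinders}

For the Ricci flow induced by a complete shrinking GRS, we have $S=0$, and the modified flow is stationary. Whether $(x,s)$ is regular thus depends only on $x$.

Lemmas \ref{local} and \ref{extend} remain valid for the sequence $(M_i,g_i,f_i,p_i)$ of Theorem \ref{split}. Indeed, the constants $R+|\nabla f_i|^2-f_i$ converge, and $R\geq0$ by \cite{Che}. So the bounds on $f_i$ in (B) follow from the curvature bounds and the soliton equation. The convergence also bounds the entropies of the $M_i$ from below, so they are uniformly noncollapsed by \cite{LW20}. Since Theorem \ref{pseudo} covers these flows, the proof of Lemma \ref{extend} is unchanged.

\medskip
\noindent\emph{Proof of Theorem \ref{split}.} Let $r_i\leq\infty$ be the largest radius such that every point of $B(p_i,r_i)$ is regular. Lemma \ref{extend}, applied with slowly growing radii, shows that $r_i\to\infty$.

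Suppose that $r_i<\infty$ along a subsequence, and define $\delta_i$ by $10\sqrt{\ell_i}=r_i$. Then (A) and (B) hold. By Theorem \ref{static}$(i)$ and Lemma \ref{extend}, every point of $B(p_i,\frac12e^{10}\sqrt{\ell_i})$ is regular for large $i$. This contradicts the definition of $r_i$.

Thus every point of $M_i$ is regular for large $i$, so (A) and (B) hold for \emph{any} choice of $\delta_i\to0$. As in Lemma \ref{potential}, $M_i$ is the union of $\Omega_{b_0}$ and the outgoing gradient lines of $f_i$, where $b_0$ is the constant of that lemma. The $\Gamma$-cover of $\Omega_{b_0}$ therefore extends to a complete shrinking GRS $\hat M_i$ covering $M_i$.

We now use the following theorem of Cheng and Zhou \cite{ChZ}. On a complete shrinking GRS, $-L$ has discrete spectrum $0=\mu_0<\mu_1\leq\cdots$, with $\mu_1\geq\frac12$. If $\mu_k=\frac12$, then the soliton splits off a Gaussian factor $\R^k$.

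Suppose that $\mu_k(\hat M_i)>\frac12$ along a subsequence. Choose $\delta_i\to0$ with $\delta_i^{1/2}<\mu_k(\hat M_i)-\frac12$. By the min-max principle and Proposition \ref{key},
\[
\mu_k(\hat M_i)\leq\lambda_k\leq\tfrac12+\delta_i^{1/2}
\]
for infinitely many $i$, a contradiction. Hence $\hat M_i=N_i\times\R^k$ for large $i$.

The Euclidean coordinates on $\hat M_i$ have orthonormal parallel gradients, and satisfy $z_a=2\langle\nabla f_i,\nabla z_a\rangle$. Up to rotations, they therefore converge to the coordinates on $N\times\R^k$. Their common zero set $N_i$ is connected, and it contains a closed component converging smoothly to $N$. So $N_i$ is closed and converges to $N$. $\square$

\medskip
\noindent\emph{Proof of Corollary \ref{rigid}.} Lemma \ref{pair}, with $\sigma=0$, shows that $N_i$ has entropy $\Theta_N$ for large $i$. Thus $M_i$ has entropy $\Theta_N-\log|\Gamma|=\Theta$.

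If $N$ is rigid, then $N_i$ is isometric to $N$ for large $i$. Along a subsequence of any given subsequence, we can choose the isometries so that the deck transformations of $\hat M_i$ define homomorphisms $\Gamma\to\operatorname{Isom}(N)\times O(k)$ converging to the one which defines $\bar M$. Sufficiently close homomorphisms from a finite group to a compact Lie group are conjugate. Hence $M_i$ is isometric to $\bar M$ for large $i$. $\square$

\end{document}
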